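# The critical branching index for pathwise uniqueness of planar super-Brownian motion with $(1+\beta)$-stable branching

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<\beta<1$, the density of super-Brownian motion in $\mathsf R^2$ with branching of index $1+\beta$ solves a stochastic heat equation driven by one-sided stable noise. We show that there is a critical value $\beta_{\rm c}\in[0.588,0.619]$ such that this equation is pathwise unique for $\beta<\beta_{\rm c}$ and is not pathwise unique for $\beta>\beta_{\rm c}$. At $\beta_{\rm c}$, the principal eigenvalue of a killed Ornstein–Uhlenbeck operator crosses $1$.

## 1. Introduction and statement of results

### 1.1. Background and purpose

Fix $\beta\in(0,1)$ and put $\alpha:=1+\beta$. Let $\tilde N$ be a compensated Poisson measure with intensity $dt\,dx\,\nu(dz)$, where $\nu(dz):=z^{-1-\alpha}dz/\Gamma(-\alpha)$ on $(0,\infty)$. Then $L(dt,dx):=\int z\,\tilde N(dt,dx,dz)$ is an $\alpha$-stable noise without negative jumps. We study nonnegative solutions of
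$$
\partial_tX=\tfrac12\Delta X+X_-^{1/\alpha}\dot L\qquad\text{on }\mathsf R_+\times\mathsf R^d. \tag{1.1}
$$
Mytnik [12] constructed solutions for $d<2/\beta$. They are densities of super-Brownian motion with branching mechanism $v\mapsto v^\alpha$, so their law is unique. He left open whether they are pathwise unique.

Progress so far concerns $d=1$. Yang and Zhou [16] proved pathwise uniqueness for $\alpha<\sqrt5-1$. The recent preprint [17] obtains a sharp threshold on the line, by linearizing the log-Laplace equation at its very singular solution. It is the closest work to ours, although none of its results is used below.

For Gaussian white noise, pathwise uniqueness holds for Hölder coefficients of index at least $3/4$ (Mytnik and Perkins [14], Li, Xiong and Yang [9]). Below $3/4$ it can fail among signed solutions [10]. Li and Sun [8] disproved it for nonnegative solutions with the square root coefficient.

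For $d\ge2$ the density is locally unbounded wherever there is mass [13], and we know of no published result on pathwise uniqueness. The *purpose* of this paper is to find the threshold in the plane, the highest dimension in which (1.1) has solutions for all $\beta$.

**Convention 1.1.** From now on $d=2$, and initial measures are finite, deterministic and compactly supported. A *solution* is an adapted càdlàg process of finite measures that has a predictable density $X(t,x)$ with respect to $dt\,dx$ and satisfies (1.1) when tested against functions in $C_{\rm b}^2$. *Pathwise uniqueness* means that any two solutions with the same noise and the same initial measure coincide.

### 1.2. Statement of results

Put $a:=1/\beta-1$. The log-Laplace equation
$$
\partial_tv=\tfrac12\Delta v-v^\alpha \tag{1.2}
$$
has a *very singular solution* $V(t,x)=t^{-1/\beta}F(x/\sqrt t)$. It is the increasing limit, as $\lambda\uparrow\infty$, of the solutions with data $\lambda\delta_0$ [2, 6]. The profile $F$ is positive, smooth and radial. With $s=|x|^2/2$ we write
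$$
F=e^{-s}h(s),\qquad G:=F^\beta .
$$
By [2], $h(s)\sim C_\infty s^a$ as $s\uparrow\infty$, for some $C_\infty>0$.

Let $\mathcal L:=\frac12\Delta-\frac12x\cdot\nabla$. Denote by $\lambda_0=\lambda_0(\beta)$ the lowest eigenvalue of $-\mathcal L+\alpha G$ in $L^2(e^{-|x|^2/2}dx)$.

**Theorem 1.2 (Dichotomy in the plane).**

(a) *(Critical index).* There is $\beta_{\rm c}\in[0.588,0.619]$ such that $\lambda_0>1$ for $\beta<\beta_{\rm c}$ and $\lambda_0<1$ for $\beta>\beta_{\rm c}$.

(b) *(Uniqueness).* If $\beta<\beta_{\rm c}$, pathwise uniqueness holds for (1.1).

(c) *(Nonuniqueness).* If $\beta>\beta_{\rm c}$, then for some initial measure there are two different solutions driven by the same noise.

**Remark 1.3 (Scope).** We do not decide the single case $\beta=\beta_{\rm c}$. Part (c) is not claimed for every initial measure.

### 1.3. Some discussion

Put $\delta:=2(\lambda_0-a)$. For quadratic branching on the line, Mueller, Mytnik and Perkins [11] showed that the analogue of $\lambda_0$ governs the boundary of the zero set. In our setting about $\rho^{\delta-4}$ parabolic boxes of side $\rho$ meet this boundary, and each carries mass of order $\rho^{2/\beta}$. Away from these boxes the noise coefficient is effectively Lipschitz. Their total mass is $\rho^{2\lambda_0-2}$, which explains (b). To prove (b) we use a linear equation with an $L^1$ bound that does not depend on its coefficient, an idea that also underlies [9].

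For (c) we perturb the noise slightly and show that the solution still changes by a fixed amount, in the spirit of noise sensitivity [1]. Law-preserving perturbations near the zero set are also the mechanism in [8].

The main difficulty is to show that a difference of mass $r$ becomes macroscopic with probability $r^{1+o(1)}$. We reduce this to a statement about a single superprocess: immigration along a Brownian path, at $1/\alpha$ times the size-biasing rate, makes the law singular. Proving this for all $\beta>\beta_{\rm c}$ requires explicit bounds on $\lambda_0$ and $F$.

### 1.4. Laplace functionals and spines

We recall standard facts (see [3, 12]). Write $\mathsf p_t$ and $S_t$ for the heat kernel and semigroup, $|\mu|$ for total mass, and $\mathbf P_\mu$ for the law of a solution. Every solution is a superprocess in its own given filtration:
$$
\mathbf E\big[e^{-\langle X_{r+t},\phi\rangle}\mid\mathcal F_r\big]=e^{-\langle X_r,v^\phi_t\rangle}.
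$$
Here $v^\phi$ solves (1.2) with data $\phi\ge0$, and $v^\phi_t\le(\beta t)^{-1/\beta}$. For the density this also holds with $\phi=\lambda\delta_x$. The jumps $z\delta_y$ of $X$ have compensator $dt\,X_t(dy)\,\nu(dz)$. The martingale $|X_t|$ has moments of all orders below $\alpha$, and so does the density, after integration over bounded space-time sets.

The Keller–Osserman bound for (1.2) and the Feynman–Kac formula give
$$
\mathbf P_\mu(\text{mass reaches distance } r \text{ from } \operatorname{supp}\mu\text{ by time }t)\le C|\mu|\,r^{-2/\beta}e^{-cr^2/t}. \tag{1.3}
$$
Equation (1.1) is invariant when space, time and mass are scaled by $\rho$, $\rho^2$ and $\rho^{2/\beta}$. Accordingly we put $\phi_\rho:=\rho^{-2/\beta}\phi(\cdot/\rho)$.

For $\theta\in\{1,\alpha\}$ we define $\mathbf Q^\theta_{\mu,x}$ as follows. Run a Brownian motion $B$ from $x$, called the *spine*. At rate $(\theta/\alpha)\,z\,\nu(dz)\,dt$, start independent superprocesses from $z\delta_{B_t}$. Add an independent superprocess started from $\mu$. The sum $X$ satisfies
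$$
\mathbf Q^\theta_{\mu,x}\big[e^{-\langle X_t,\phi\rangle}\mid B\big]=\exp\Big\{-\langle\mu,v^\phi_t\rangle-\theta\int_0^tv^\phi_{t-r}(B_r)^\beta dr\Big\}. \tag{1.4}
$$
The total mass of the immigrants is independent of $B$, and at time $t$ it has Laplace transform $(1+\beta t\lambda^\beta)^{-\theta/\beta}$. The case $\theta=\alpha$ is size-biasing (cf. [5]):
$$
\mathbf E_\mu\int X_t(dy)\,\Phi(X_t,y)=\int\mu(dx)\,\mathbf Q^\alpha_{\mu,x}[\Phi(X_t,B_t)]. \tag{1.5}
$$
We write $\mathbf Q:=\mathbf Q^1$ and call this the *thinned spine*.

### 1.5. Organization of the paper

Section 2 contains the analytic tools and the proof of part (a). Parts (b) and (c) are proved in Sections 3 and 4. The singularity statement needed in Section 4 is proved in Section 5.

## 2. Auxiliary tools

The letters $c,C$ denote positive constants that may change from line to line. A constant $C$ in an exponent depends only on $\beta$. A quantity is *negligible* if it is smaller than every power of the scale parameter.

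### 2.1. On the principal eigenvalue

On radial functions $\mathcal L=s\partial_s^2+(1-s)\partial_s$, and (1.2) becomes
$$
\mathcal Lh=(G-a)h,\qquad\text{that is,}\qquad (se^{-s}h')'=e^{-s}(G-a)h. \tag{2.1}
$$
In particular $h'=O(s^{a-1})$, so boundary terms at infinity vanish below. Put
$$
\|h\|^2:=\int_0^\infty h^2e^{-s}ds,\qquad \overline f:=\|h\|^{-2}\int_0^\infty fh^2e^{-s}ds,\qquad \xi:=h'/h .
$$
By (2.1), $h$ is the ground state of $-\mathcal L+G$ with eigenvalue $a$, and $a-\overline G=\overline{s\xi^2}\ge0$. Using $h$ as a trial function gives $a\le\lambda_0\le\alpha a$. Hence $0\le\delta<2$.

**Lemma 2.1 (Monotonicity).** The function $\beta\mapsto\lambda_0(\beta)$ is strictly decreasing.

*Proof.* The potential $W=\alpha G$ satisfies
$$
\frac{\Delta W+x\cdot\nabla W}{2W}+\frac a2|\nabla\log W|^2+1=\frac\beta\alpha W .
$$
Let $\tilde W$ correspond to $\tilde\beta>\beta$. The ratio $\tilde W/W$ vanishes at infinity, so it has a maximum. At that point $\nabla\log\tilde W=\nabla\log W$ and $\Delta\tilde W/\tilde W\le\Delta W/W$. Since $\tilde a<a$, we get $(\tilde\beta/\tilde\alpha)\tilde W\le(\beta/\alpha)W$ there. Thus $\tilde W<W$ everywhere. ∎

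**Lemma 2.2 (Lower bound).** Let $\beta>1/2$, and let $\kappa\in(0,1)$ satisfy $\beta+\kappa(2+\beta)\le2\alpha\sqrt\kappa$. Then
$$
\delta\ge2(1-\kappa)(1-\beta)\frac{2\beta-1}{2\beta-1+\kappa}.
$$

*Proof.* Consider $H:=-\mathcal L+\alpha G-a$ on radial functions. Its lowest eigenvalue is $\delta/2$, and $Hh=\beta Gh$.

Differentiating $V$ in time shows that $h(q-1/\beta)$, with $q:=s(1-\xi)$, is an eigenfunction with eigenvalue $1$. By (2.1), $q'=q^2/s-q+1/\beta-G$. Comparing $V$ with the stationary solution $(2/\beta^2)^{1/\beta}|x|^{-2/\beta}$ of (1.2) gives $G<1/(\beta^2s)$. So $q'>0$ whenever $q=1/\beta$. The eigenfunction therefore changes sign exactly once, and $1$ is the second eigenvalue. Consequently $(H-\delta/2)(H-1)\ge0$. Applied to $h$, this is Temple's inequality [15]:
$$
\tfrac\delta2\big(1-\beta\overline G\big)\ge\beta\overline G-\beta^2\overline{G^2}. \tag{2.2}
$$

Note that $G'=\beta G(\xi-1)$. Multiplying (2.1) by $hG$ and integrating, and integrating $(sGh^2e^{-s})'$, we obtain
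$$
\overline{G^2}-a\overline G=\overline{sG\,\xi(\beta-\alpha\xi)},\qquad \overline G=\overline{sG\,(\alpha-(2+\beta)\xi)} .
$$
The hypothesis on $\kappa$ says that $\xi(\beta-\alpha\xi)\le\kappa(\alpha-(2+\beta)\xi)$ for all real $\xi$. Thus $\overline{G^2}\le(a+\kappa)\overline G$.

The spectrum of $-\mathcal L$ on radial functions is $\{0,1,2,\dots\}$, so $\overline{(G-a)^2}\ge a-\overline G$. Combining the last two inequalities gives $\overline G\ge a(1-a)/(1-a+\kappa)$. Finally (2.2) yields $\delta/2\ge\beta(1-\kappa)\,\beta\overline G/(1-\beta\overline G)$, and the claim follows. ∎

*Proof of Theorem 1.2(a).* For $\beta=0.588$ we may take $\kappa=0.052$, which gives $\lambda_0\ge0.7006+0.3014>1$. For $\beta\ge0.619$ we have $\lambda_0\le(1-\beta^2)/\beta<1$. Now apply Lemma 2.1. ∎

The value $\kappa=0.057$ is admissible for all $\beta\le0.62$. The resulting bound is concave in $\beta$, so its values at the endpoints give
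$$
\delta\ge0.57\qquad\text{for }0.588\le\beta\le0.62. \tag{2.3}
$$

**Lemma 2.3 (The constant at infinity).** If $0.588\le\beta\le0.6$, then $C_\infty/\|h\|^2\le1.36$.

*Proof.* Put $k:=\beta/(2-\beta)$ and $h_1:=c_1(1+ks)^a$, where $c_1^\beta=a(1+ak)$. Since $(1+ks)^{2-\beta}\le e^{\beta s}$,
$$
a+\frac{\mathcal Lh_1}{h_1}\ge\frac{a(1+ak)}{1+ks}\ge e^{-\beta s}h_1^\beta .
$$
Suppose $h_1>h$ on a maximal interval. There $se^{-s}(h_1'h-h_1h')$ increases strictly from a nonnegative to a nonpositive value, which is impossible. So $h\ge h_1$. We have $2/3\le a\le0.701$ and $k\ge0.4164$, so Jensen's inequality gives $\|h\|\ge c_1(1+k)^a\ge0.959$.

Next, $h_2:=(s-a)^a$ satisfies $\mathcal Lh_2+ah_2<0$ for $s>a$. Hence $se^{-s}(h'h_2-hh_2')$ increases to $0$, and $h/h_2$ decreases to $C_\infty$. It follows that
$$
\|h\|\ge C_\infty\big(e^{-a}\Gamma(1+2a)\big)^{1/2}\ge0.768\,C_\infty .
$$
Multiply the two bounds. ∎

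### 2.2. Regions of low density

For $\phi\ge0$ and a Brownian motion $B$ started at $z$, put
$$
\omega_\phi(t,z):=\mathbf E_z\exp\Big\{-\alpha\int_0^tv^\phi_r(B_r)^\beta dr\Big\}.
$$
By (1.4), (1.5) and time reversal of $B$, for $\psi\ge0$,
$$
\int dy\,\mathbf E_\mu\big[\langle X_t,\psi(\cdot-y)\rangle e^{-\langle X_t,\phi(\cdot-y)\rangle}\big]=\vartheta\,|\mu|\int\psi(z)\,\omega_\phi(t,z)\,dz, \tag{2.4}
$$
where $\exp\{-|\mu|(\beta t)^{-1/\beta}\}\le\vartheta\le1$.

**Lemma 2.4 (Decay exponent).** Let $0\le\phi\le Ce^{-c|x|^2}$ with $\int\phi>0$, and let $\eta\in(0,1)$. For $t\ge1$,
$$
\omega_\phi(t,z)\le C(1+|z|)^Ct^{-\lambda_0+\eta},\qquad \inf_{|z|\le1}\omega_\phi(t,z)\ge c\,t^{-\lambda_0-\eta}.
$$

*Proof.* For such data, $t^{1/\beta}v^\phi_t(\sqrt t\,x)\to F(x)$ locally uniformly (Escobedo and Kavian [4]). The process $e^{-\tau/2}B_{e^\tau}$ has generator $\mathcal L$. In these variables the killing rate therefore converges locally uniformly to $\alpha G$, and eventually it exceeds $\alpha G-\eta$ everywhere.

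From time $\log(1+|z|^2)$ on, the density of the process with respect to its invariant law is bounded in $L^2$. The spectral theorem now gives the upper bound. For the lower bound, confine the process to a large ball. The Dirichlet eigenvalue tends to $\lambda_0$ as the ball grows. ∎

Given small $\rho,\eta>0$, we always put
$$
R:=\rho^{-\eta},\qquad\ell:=\rho/R .
$$
A measure $\mu$ is *isolated at* $y$ if $\mu(B(y,\rho))=\mu(B(y,\ell/2))\in[1.3,1.7]\,\ell^{2/\beta}$. Let $\varphi(x):=e^{-|x|^2}$.

**Lemma 2.5 (Isolation).** There are $t_0\in(0,\frac12)$ and $C_0$ with the following property. Let $\theta\in\{1,\alpha\}$ and $|x-y|\le2\rho$. Under $\mathbf Q^\theta_{\mu,x}$, consider these independent events at time $t_0\rho^2$:

- $D$: the descendants of $\mu$ do not charge $B(y,\rho)$.
- $D'$: the spine and all immigrant mass lie in $B(y,\ell/2)$, and this mass is in $[1.3,1.7]\,\ell^{2/\beta}$.

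Then $D$ has probability at least $\exp\{-C_0\langle\mu,\varphi_\rho(\cdot-y)\rangle\}$, and $D'$ has probability at least $cR^{-C}$.

*Proof.* Take $\rho=1$. For $D$, use the branching property, (1.3) with $t_0$ small, and the bound $v_t\le(\beta t)^{-1/\beta}$.

For $D'$, fix a small constant $\epsilon_0$. The spine stays in $B(y,\ell/4)$ during the last $\epsilon_0\ell^2$ time units with probability at least $c\ell^2$. All earlier immigrants are extinct with probability $(\epsilon_0\ell^2/t_0)^{\theta/\beta}$. With probability at least $c$, one later immigrant has initial mass in $[1.4,1.6]\,\ell^{2/\beta}$. If $\epsilon_0$ is small, then with high conditional probability the final total mass is in the required range and, by (1.3), no mass travels a distance $\ell/4$. ∎

## 3. Pathwise uniqueness: Proof of Theorem 1.2(b)

Throughout this section $\lambda_0>1$. Fix $\gamma\in(\alpha,2\wedge\alpha^2)$. For $K\ge1$, let $\bar L$ be $L$ with the atoms larger than $K$ deleted and their compensator kept. Thus $\bar L$ is a martingale measure with bounded jumps plus a negative drift.

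Let $b$ be predictable, with values in $[0,1]$ and bounded support. For bounded predictable $f$ with bounded support, consider
$$
U_t(x)=\int_0^t\!\!\int\mathsf p_{t-r}(x-y)\,(bU+f)(r,y)\,\bar L(dr,dy). \tag{3.1}
$$
The function $\|\mathsf p_t\|_\gamma^\gamma=Ct^{1-\gamma}$ is integrable at $0$. So the Burkholder–Davis–Gundy inequality and Picard iteration give a unique solution in $L^\gamma(\Omega\times[0,T]\times\mathsf R^2)$, and it is linear in $f$.

**Lemma 3.1 (Response to one box).** Let $f$ vanish outside $[k,k+1]\times Q$, where $Q$ is a unit square, and let $k'\le k$. Put $\mathfrak m:=\mathbf E[\iint|f|^\alpha\mid\mathcal F_{k'}]^{1/\alpha}$. Then
$$
\mathbf E\int_0^T\|U_t\|_1dt\le C(1+T)\,\mathbf E\,\mathfrak m,
$$
with $C$ independent of $K$ and $b$.

*Proof.* First replace $f\,d\bar L$ in (3.1) by a forcing $dA$ of finite variation, of the form $f_1\,dN+f_2\,dt\,dx$. We claim that
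$$
\mathbf E\|U_t\|_1\le\mathbf E|A|, \tag{3.2}
$$
where $|A|$ is the total variation. By linearity we may take $A\ge0$. Remove from the multiplicative term the compensated atoms smaller than $\epsilon$. What remains is a heat equation with a bounded potential and finitely many nonnegative multiplicative jumps, so its solution is nonnegative. These solutions converge in $L^\gamma$ as $\epsilon\downarrow0$. Hence $U\ge0$, and (3.2) follows by taking expectations.

Now condition on $\mathcal F_{k'}$. Let $Z$ solve
$$
Z_t(x)=\int e^{-\Lambda(t-r)}\mathsf p_{t-r}(x-y)\,z\big(bZ\mathsf 1_{\{z\le1\}}+f\mathsf 1_{\{|f|z\le\mathfrak m,\,z\le K\}}\big)\tilde N(dr,dy,dz),
$$
the integral being over $r<t$. The small jumps in the second term have $\gamma$th moment density at most $C\mathfrak m^{\gamma-\alpha}|f|^\alpha$. For a large constant $\Lambda$, Picard iteration in a weighted norm therefore gives
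$$
\mathbf E\iint|Z|^\gamma e^{\operatorname{dist}(x,Q)+t-k}dx\,dt\le C\mathfrak m^\gamma .
$$
By Hölder's inequality, $\mathbf E\iint|Z|\le C\mathfrak m$.

The difference $U-Z$ solves the linear equation with a forcing of finite variation. This forcing consists of $\Lambda Z\,dt\,dx$, the part of $bZ\,d\bar L$ with $z>1$, and the remaining part of $f\,d\bar L$. Its expected variation is at most
$$
C\,\mathbf E\iint\big(|Z|+\mathfrak m^{1-\alpha}|f|^\alpha+|f|\big)\le C\mathfrak m .
$$
Apply (3.2). ∎

*Completion of the proof of Theorem 1.2(b).* Let $X,Y$ be solutions with the same noise, both started from $\mu$. Fix a large ball and then a large $K$. Let $\tau$ be the first time that $X$ or $Y$ charges the complement of the ball, or that $N$ has an atom larger than $K$ in the ball. It suffices to show $X=Y$ before $\tau\wedge T$.

Rescale so that a small length $\rho$ becomes $1$. The initial mass is now $|\mu|\rho^{-2/\beta}$, and the time horizon is $T\rho^{-2}$. Put $D:=Y^{1/\alpha}-X^{1/\alpha}$. Up to the stopping time define
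$$
b:=\frac D{Y-X}\mathsf 1_{\{X\vee Y>1\}}\in[0,1],\qquad f:=D\mathsf 1_{\{X\vee Y\le1\}},
$$
with $0/0:=0$. Afterwards set $b=f=0$. Since $\gamma/\alpha<\alpha$, the stochastic convolution of the stopped $D$ with $\bar L$ lies in $L^\gamma$. It solves (3.1) and equals $Y-X$ before $\tau$.

Decompose $f$ over unit boxes and apply Lemma 3.1. In the original units,
$$
\mathbf E\int_0^{\tau\wedge T}\|Y_t-X_t\|_1dt\le C\rho^{2/\beta}\sum_{\text{boxes}}\mathbf E\,\mathfrak m . \tag{3.3}
$$
The boxes with $k\le\rho^{-a}$ contribute at most $C\rho^{2/\beta-2-a}=C\rho^a$.

For the other boxes take $k'=k-1$. We have $|f|^\alpha\le X\mathsf 1_{\{X\le1\}}+Y\mathsf 1_{\{Y\le1\}}$, and we treat the first term. Note that $X\mathsf 1_{\{X\le1\}}\le C(e^{-X}-e^{-2X})$, and that $c\,\mathsf p_t\le v_t^{\delta_0}\le v_t^{2\delta_0}\le2\mathsf p_t$ for $t\le2$. For any $y\in Q$, the contribution to $\mathfrak m$ is therefore, up to a negligible term, at most
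$$
C(n\wedge1)^{1/\alpha}e^{-cn'}\le Cne^{-cn'}+C\sum_{j\ge0}2^{j\beta/\alpha}ne^{-2^jn}.
$$
Here $n:=X_{k-1}(B(y,R))$ and $n':=X_{k-1}(B(y,1))$.

Average over $y\in Q$, sum over $Q$, and use (2.4) and Lemma 2.4. In the $j$th term, at the point $z$, bound $2^j\mathsf 1_{B(0,R)}$ from below by $2^j$ times the indicator of a ball of radius $2^{-j\beta/2}$ whose closure contains $z$, and rescale. This gives
$$
\rho^{2/\beta}\sum_Q\mathbf E\,\mathfrak m\le CR^Ck^{-\lambda_0+\eta}\sum_{j\ge0}2^{j\beta(1/\alpha-\lambda_0+\eta)}
$$
up to a negligible term. For small $\eta$ the series converges. Summing over $k>\rho^{-a}$ bounds the right side of (3.3) by $C\rho^a+C\rho^{a(\lambda_0-1)-C\eta}$. Choose $\eta$ small and let $\rho\downarrow0$. ∎

## 4. Nonuniqueness: Proof of Theorem 1.2(c)

We need the following result, whose proof is postponed to Section 5.

**Proposition 4.1 (Singularity of the thinned spine).** Let $\beta\ge0.588$. There are increasing events $\mathcal A^T\in\sigma(X_t:0<t\le T)$ such that, for all $\mu$ and $x$,
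$$
\mathbf P_\mu(\mathcal A^T)=0,\qquad\lim_{T\uparrow\infty}\mathbf Q_{\mu,x}(\mathcal A^T)=1 .
$$

### 4.1. Perturbed pairs

Let $L^0,L^1,L^2$ be independent noises and let $0<\epsilon\le1/2$. An *$\epsilon$-pair* consists of solutions $X$ and $Y$, on one filtered space, driven by $(1-\epsilon)^{1/\alpha}L^0+\epsilon^{1/\alpha}L^i$ with $i=1$ and $i=2$ respectively. Rescaling a pair, or conditioning and restarting it at a stopping time, gives a pair with the same $\epsilon$. All constants below are independent of $\epsilon$.

Put $U:=Y-X$, $W:=(X+Y)/2$, $D:=Y^{1/\alpha}-X^{1/\alpha}$, and
$$
M_t:=|Y_t|-|X_t|,\qquad m_t:=|X_t|+|Y_t|,\qquad\mathcal D_t:=\int\big((1-\epsilon)|D|^\alpha+\epsilon(X+Y)\big)dx .
$$
The absolute jump sizes of the martingale $M$ have compensator $\mathcal D_t\,dt\,\nu(dz)$. Also $\mathcal D_t\le m_t$, and by Hölder's inequality
$$
\|U_t\|_1\le C\,\mathcal D_t^{1/\alpha}m_t^{\beta/\alpha}. \tag{4.1}
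$$
For a parameter $q\ge2$, we measure the discrepancy of the pair by
$$
J:=\mathbf E\int_0^\infty(1+t)^{-q}\frac{\mathcal D_t}{1+m_t}\,dt\le1 .
$$

**Lemma 4.2 (Linearization).** Let $f(X)=\exp\{-\sum_{i\le k}\langle X_{t_i},\phi_i\rangle\}$, where $0<t_1<\dots<t_k=T$, the $\phi_i\in C_{\rm b}^2$ are nonnegative, and $\inf\phi_k>0$. Then
$$
\Big|\mathbf E[M_Tf(W)]-\int U_0(dx)\,\mathbf Q_{W_0,x}[f]\Big|+\big|\mathbf Ef(W)-\mathbf P_{W_0}[f]\big|\le C_fJ .
$$
Moreover, there are deterministic $w_t,v_t$ on $[0,1]$, bounded between positive constants, such that $\Theta_t:=w_tM_te^{-v_tm_t/2}$ satisfies $|\mathbf E\Theta_S-\Theta_0|\le CJ$ for all stopping times $S\le1$.

*Proof.* Solve backward in time
$$
\partial_tv+\tfrac12\Delta v=v^\alpha,\qquad\partial_tw+\tfrac12\Delta w=v^\beta w,\qquad w_T=1,
$$
adding $\phi_i$ to $v$ at time $t_i$. Then $v$ is bounded away from $0$, and $\mathbf Q_{\mu,x}[f]=w_0(x)e^{-\langle\mu,v_0\rangle}$ by (1.4).

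Put $\sigma:=(X^{1/\alpha}+Y^{1/\alpha})/2$. Between the times $t_i$, Itô's formula shows that the bounded process $\langle U_t,w_t\rangle e^{-\langle W_t,v_t\rangle}$ has drift
$$
e^{-\langle W,v\rangle}\Big[\langle U,w\rangle\int v^\alpha(\sigma^\alpha-W)\,dx+\int v^\beta w\,(U-\alpha D\sigma^\beta)\,dx+O\big(\epsilon m(1+m)\big)\Big].
$$
The derivative of $x^\alpha$ is $\beta$-Hölder, so $\sigma^\alpha-W$ and $U-\alpha D\sigma^\beta$ are $O(|D|^\alpha)$. The drift is thus $O(\mathcal D/(1+m))$. The same bound holds for the drift of $e^{-\langle W,v\rangle}$. This proves the first claim. For the second, take $k=T=1$ and $\phi_1\equiv1$. ∎

### 4.2. Amplification of small differences

Let $\mathcal R_t$ be the smallest radius of a centered ball containing the supports of $X$ and $Y$ up to time $t$. Put $n_t:=\max(1,m_t,\mathcal R_t^{2/\beta})$.

**Proposition 4.3 (Amplification).** Let $\beta\ge0.588$, $p\in(1,\alpha)$ and $q':=\beta q+p$. There is $c>0$ such that every $\epsilon$-pair satisfies $J\ge c\,|M_0|^pn_0^{-q'}$.

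*Proof.* Rescaling mass by $n_0$ reduces $n_0$ to $1$ and increases $J$ by a factor of at most $n_0^{\beta q}$. So it suffices to bound from below, uniformly in $r_0>0$,
$$
\gamma(r_0):=\inf\{J/|M_0|^p:\ n_0=1,\ |M_0|\ge r_0\}.
$$
Integrate the second statement of Lemma 4.2 over $t\le1$, and use (4.1) and Hölder's inequality. For $n_0=1$ this gives $|M_0|\le CJ^{1/\alpha}$. Hence $\gamma(r_0)>0$.

Suppose that $\gamma:=\gamma(r_0)\to0$ along a sequence. Choose pairs with $n_0=1$, $r:=|M_0|\ge r_0$ and $J\le2\gamma r^p$. Then $J=o(r)$.

*Step 1: a moment bound.* Restart at a stopping time $S\le T$. On $\{|M_S|\ge rn_S\}$, the restarted pair has discrepancy at least $\gamma|M_S|^pn_S^{-q'}$. Its expected discrepancy is at most $(1+T)^qJ$. Therefore $\mathbf E[|M_S/r|^pn_S^{-q'}]\le C_T$.

By (1.3), $\mathcal R_T$ has all moments. Hölder's inequality now gives, for fixed $p'\in(1,p)$ and $c>0$,
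$$
\mathbf E\big[|M_S/r|^{p'}e^{-cm_S}\big]\le C_T . \tag{4.2}
$$
This step used only $n_0\le C$, $r\ge r_0$ and $J\le C\gamma r^p$.

*Step 2: control of total variation.* Let $S:=\inf\{t:|M_t|>Ar\}$. By (4.2), $\mathbf E[|\Theta_S|;S\le1]\le CA^{1-p'}r$. For a large constant $A$, Lemma 4.2 therefore gives $\mathbf E[|M_t|;t<S]\ge cr$ for $t\le1$.

At most one jump of $M$ up to time $S$ exceeds $2Ar$, so $\mathbf E\int_0^S\mathcal D_tdt\le Cr^\alpha$. By (4.1), $\mathbf E\int_0^{S\wedge1}\|U_t\|_1dt\le Cr$.

The set of $(t,\omega)$ with $t<S\wedge1$ and $|M_t|\ge cr/2$ has measure bounded below. By Markov's inequality we can restart at a point of this set and obtain new pairs with
$$
n_0\le C,\qquad|M_0|\ge cr,\qquad\|U_0\|_{\rm TV}\le Cr,\qquad J\le C\gamma r^p .
$$
These pairs again satisfy (4.2).

*Step 3: passage to the limit.* Along a subsequence, $W_0\to\mu$ and $U_0/r\to\chi$ weakly. Here $\chi$ is a finite signed measure with $\chi(\mathsf R^2)\ne0$. By Lemma 4.2, the finite-dimensional laws of $W$ converge to those of $\mathbf P_\mu$.

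Let $f$ be a linear combination of exponential functionals at times in $(0,T]$. Lemma 4.2 and (4.2) give
$$
\Big|\int\chi(dx)\,\mathbf Q_{\mu,x}\big[fe^{-|X_T|}\big]\Big|\le C_T\|f\|_{L^{p'/(p'-1)}(\mathbf P_\mu)} .
$$
Such $f$ form an algebra generating $\sigma(X_t:0<t\le T)$. So $\int\chi(dx)\mathbf Q_{\mu,x}$ is absolutely continuous with respect to $\mathbf P_\mu$ on this $\sigma$-field. It therefore vanishes on $\mathcal A^T$. Letting $T\uparrow\infty$ gives $\chi(\mathsf R^2)=0$, a contradiction. ∎

### 4.3. Completion of the proof

Let $\beta>\beta_{\rm c}$. Then $\lambda_0<1$, that is, $2/\beta<4-\delta$. *Assume that pathwise uniqueness holds.* By the Yamada–Watanabe theorem [7], for each initial measure the solution is a nonanticipating measurable function of the noise.

A solution on a stochastic interval can be continued, with a fresh noise on an extended space, to a global solution. It therefore agrees with the strong solution on that interval.

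Call a pair *standard* if $X_0$ and $Y_0$ are supported in the closed unit ball, $1\le|X_0|\le2$, and $|Y_0|\le4$. Let $j_\epsilon$ be the infimum of $J$ over standard $\epsilon$-pairs. Since $\mathcal D\ge\epsilon m$, we have $j_\epsilon>0$.

Let $C_1=C_1(\beta)$ be a constant fixed below. Choose $p>1$ and $\eta>0$ with
$$
2p(1+\eta)/\beta+\eta<4-\delta-C_1\eta, \tag{4.3}
$$
and put $q:=1+5/\eta$. Define $\rho$ by $j_\epsilon=\rho^{4-\delta-C_1\eta}$. Let $\tau$ be the first time that $M$ jumps by at least $\ell^{2/\beta}$ in absolute value.

**Lemma 4.4 (Existence of a jump).** Fix $\eta'>0$. If $\rho$ is small enough, every standard $\epsilon$-pair satisfies $\pi:=\mathbf P(\tau\le2)\ge\rho^{\eta'}$.

*Proof.* Suppose $\pi<\rho^{\eta'}$.

*Step 1: low density before $\tau$.* Let $\phi:=Ce^{-|x|^2/2}$ with $C$ large, and put
$$
\mathcal V_t:=\rho^{-2-2/\beta}\int dy\,X_t(B(y,\rho))\,e^{-\langle X_t,\phi_\rho(\cdot-y)\rangle}.
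$$
By (2.4), Lemma 2.4 and scaling, $\mathbf E\mathcal V_t\ge\rho^{\delta-2+o(1)}$ for $t\in[\frac12,1]$. Since $\lambda_0<1$, the same results give
$$
\mathbf E\Big[\int_\tau^1\mathcal V_tdt;\ \tau\le1\Big]\le\rho^{\delta-2-o(1)}\,\mathbf E[|X_\tau|;\tau\le1]\le\rho^{\delta-2-o(1)}\pi^c .
$$
Hence $\int_{1/2}^1\mathbf E[\mathcal V_t;\tau>t]\,dt\ge\rho^{\delta-2+\eta}$.

*Step 2: isolated points.* Let $I_t$ count the $y\in\rho\mathsf Z^2$ at which $X_t$ is isolated. By (1.5) and Lemma 2.5,
$$
\mathbf E[I_{t+t_0\rho^2}\mid\mathcal F_t]\ge cR^{-C}\mathcal V_t .
$$
Points with $|y|>R$ contribute negligibly, and we discard them. Then $I_t\le CR^2\rho^{-2}$. We also have
$$
\int_0^\infty\mathbf P(t<\tau\le t+\rho^2)\,dt\le\rho^2 . \tag{4.4}
$$
So replacing $\{\tau>t\}$ by $\{\tau>t+t_0\rho^2\}$ costs at most $CR^2$. We conclude that
$$
\int_0^2\mathbf E[I_t;\tau>t]\,dt\ge\rho^{\delta-2+C\eta}. \tag{4.5}
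$$

*Step 3: isolation of both processes.* Note that $\mathcal D_t\ge c\int(Y-\frac32X)^+dx$ and $\mathbf E\int_0^\tau\mathcal D_tdt\le C\ell^{2\alpha/\beta}$. For a fixed $\epsilon_1>0$, the points with
$$
\int_{B(y,\rho)}(Y-\tfrac32X)^+dx>\epsilon_1\ell^{2/\beta}
$$
therefore contribute $O(\ell^2)$ to (4.5). We discard them too.

Call $y$ *active* if $X$ and $Y$ both vanish on $B(y,\rho/2)\setminus\bar B(y,\ell)$, and their restrictions to $\bar B(y,\ell)$ are standard after centering and scaling by $\ell$.

Each remaining isolated point is active a time $\epsilon_2\ell^2$ later with conditional probability at least $1/2$, up to a negligible multiple of $m_t$. Indeed, for small $\epsilon_2$ the masses in $B(y,\ell/2)$ change little and stay in $B(y,\ell)$. For $\epsilon_1\ll\epsilon_2^{1/\beta}$, the rest of $Y$ in $B(y,\rho)$ dies out. By (1.3), outside mass does not reach $B(y,\rho/2)$. Using (4.4) again, we see that (4.5) also holds for the number $I'_t$ of active points with $|y|\le R$.

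*Step 4: independent trials.* Condition on $\mathcal F_t$. From the restrictions at each active $y$, start the strong pair driven by noises that equal $L^i$ in $B(y,\rho/2)$ and are fresh independent copies outside. These local pairs are independent.

Each local pair agrees with the restriction of $(X,Y)$ to $B(y,\rho/4)$ until $X$ or $Y$ charges $B(y,\rho/4)\setminus\bar B(y,\rho/8)$. By (1.3), this happens for some $y$ within time $R\ell^2$ with a probability that is a negligible multiple of $m_t$.

For a standard pair, the probability that $M$ has a jump of absolute size at least $1$ by time $R$ is at least
$$
c\,\mathbf E\Big[1\wedge\int_0^R\mathcal D_tdt\Big]\ge c\,(j_\epsilon-R^{1-q})\ge c\,j_\epsilon/2 .
$$
By (4.3), $j_\epsilon I'_t\le1$. So on $\{\tau>t\}$,
$$
\mathbf P(\tau\le t+\rho^2\mid\mathcal F_t)\ge c\,j_\epsilon I'_t-\rho^{10}m_t .
$$
Integrating and using (4.4) gives $\rho^2\ge c\rho^{2-C_1\eta+C\eta}-C\rho^{10}$. With $C_1:=C+1$, this is false for small $\rho$. ∎

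*Proof of Theorem 1.2(c).* Let $S$ be the first time that $|M|\ge\ell^{2/\beta}/3$, so that $S\le\tau$. We have $\mathbf P(\sup_{t\le2}n_t>\Lambda)\le C/\Lambda$. Take $\Lambda=2C/\pi$, restart at $S$, and apply Proposition 4.3. For every standard pair,
$$
J\ge c\,\ell^{2p/\beta}\pi^{1+q'}.
$$
Take $\eta'=\eta/(2+2q')$ in Lemma 4.4. If $\rho$ is small, it follows that $j_\epsilon\ge\rho^{2p(1+\eta)/\beta+\eta}$. By (4.3), this contradicts the definition of $\rho$. Therefore $\inf_\epsilon j_\epsilon>0$.

Now start both processes from $\delta_0$. They are the same measurable function of two noises. These noises have a fixed law, and their difference tends to $0$ in probability as $\epsilon\downarrow0$. By Lusin's theorem, $\int_0^T\|U_t\|_1dt\to0$ in probability for every $T$. Since $\mathcal D_t\le\|U_t\|_1+\epsilon m_t$, we get $J\to0$. This contradicts $\inf_\epsilon j_\epsilon>0$, so pathwise uniqueness cannot hold. ∎

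## 5. Singularity of the thinned spine: Proof of Proposition 4.1

We look for a local pattern that appears along the thinned spine but is unlikely to appear anywhere under $\mathbf P_\mu$. The pattern has three parts. A small cluster becomes isolated, its mass then follows an atypical path, and finally an excess of jumps is seen nearby on all larger scales. The third part is needed only for $\beta\le0.6$.

Throughout, $\beta\ge0.588$ and $p:=1.238$. Put $g:=1/3$ if $\beta\le0.6$, and $g:=0$ otherwise. Then
$$
(1-p\beta)^2<\frac{2p(p-1)\beta^3}\alpha,\qquad\frac{2p}\beta<4+(p-1)(\delta+g). \tag{5.1}
$$
In the first inequality the left side is below $0.0741$ and the right side is above $0.0754$. For the second, use (2.3) and $\delta\ge0$. On $[0.588,0.6]$ it follows from $4.211<4.214$, on $(0.6,0.62]$ from $4.127<4.135$, and for $\beta>0.62$ from $2p/\beta<4$.

### 5.1. Atypical paths of the total mass

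**Lemma 5.1 (Tilting the total mass).** There are $I,I'>0$ with $I'/I>p/(p-1)$ and the following property. For $\eta_1>0$ and large $T$, there is an event $E_T$ for the total mass process such that, for initial masses in $[1,2]$,
$$
\mathbf Q(E_T)\ge e^{-(I+\eta_1)T},\qquad\mathbf P(E_T)\le e^{-(I'-\eta_1)T}.
$$
The event is decided at a stopping time at most $e^{\eta_1T}$, and on $E_T$ the mass is at most $e^{\eta_1T}$ at that time.

*Proof.* Use the Lamperti clock $\int|X_t|^{-\beta}dt$. Then $|X|/|X_0|$ is the stochastic exponential $\mathcal E(Z)$ of a Lévy process $Z$. Under $\mathbf P$ its Lévy measure is $\nu$. Under $\mathbf Q$ it is $(1+z/\alpha)\nu(dz)$, and the likelihood ratio is $\mathcal E(Z/\alpha)$. Moreover $\mathbf E[\mathcal E(Z/\alpha)_T^p\,\mathcal E(Z)_T^q]=e^{T\Psi(p,q)}$, with the convex function
$$
\Psi(p,q):=\int\big[(1+z/\alpha)^p(1+z)^q-1-(p/\alpha+q)z\big]\nu(dz),\qquad u:=p+q<\alpha .
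$$
Write $1+z/\alpha=(1+z)(1-x)$ with $x=\beta z/(\alpha(1+z))$. Use $(1-x)^p\ge1-px+\frac12p(p-1)x^2$ and evaluate the beta integrals. This gives
$$
\Psi(p,q)\ge\frac{\Gamma(\alpha-u)}{\Gamma(2-u)}\Big[(u-1)(u-p\beta)+\frac{p(p-1)\beta^3}{2\alpha}\Big].
$$
The right side is positive by (5.1). When $p$ is replaced by $1$, the same formula holds with equality, so $\Psi(1,\cdot)$ takes negative values.

The function $\Psi(p,\cdot)$ tends to infinity at both ends of its domain. Let $q_0$ be its minimizer, and put
$$
\kappa:=\partial_p\Psi(p,q_0),\qquad I:=(p-1)\kappa-\Psi(p,q_0),\qquad I':=I+\kappa .
$$
By convexity $\Psi(1,\cdot)\ge-I$, so $I>0$. Since $\Psi(p,q_0)>0$, we have $\kappa>I/(p-1)$.

Under the Esscher transform with parameters $(p,q_0)$, the processes $\log\mathcal E(Z)$ and $\log\mathcal E(Z/\alpha)$ have mean slopes $0$ and $\kappa$. Let $E_T$ be the event that both stay within $\eta_2T$ of these lines up to Lamperti time $T$. Its transformed probability tends to $1$. Undoing the transform gives all the claims when $\eta_2\ll\eta_1$. ∎

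### 5.2. Detecting the spine on larger scales

In this subsection $\beta\le0.6$. Put $t_1:=\rho^{2-2\eta}$ and $\psi_t(x):=\exp\{-2|x|^2/(3\alpha t)\}$. For a measure $\mu$ define
$$
\mathcal O(\mu):=\frac1{\log(1/t_1)}\int_{t_1}^1t^{-1/\beta}\langle\mu,S_t\psi_t^\alpha\rangle\,\frac{dt}t .
$$
Write $\mathcal O_y$ for the same functional centered at $y$.

**Lemma 5.2 (Excess of jumps).** For small $\eta$ and $\rho$, there is a functional $\Lambda\ge0$ of $(X_t)_{t\le1}$ with $\mathbf P_\mu[\Lambda]\le1$ for all $\mu$, and
$$
\mathbf Q_{\mu,x}(\Lambda\ge\rho^{-1/3})\ge c\qquad\text{whenever }\mathcal O(\mu)\le1.4\text{ and }|x|\le2\rho .
$$

*Proof.* Put
$$
\lambda:=0.14,\qquad\kappa:=0.41\,e\lambda/\beta,\qquad N_t:=t^{-1/\beta}\langle X_t,\psi_t^\alpha\rangle,\qquad A_t:=\kappa e^{-\lambda N_{t-}/\beta}.
$$
Let $\Lambda$ be the stochastic exponential over $[t_1,1]$ of the integral of $t^{-1/\beta}A_t\psi_t(y)z$ against the $\mathbf P$-compensated jump measure of $X$. It is defined pathwise, by truncating small jumps, and $\mathbf P_\mu[\Lambda]\le1$.

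Under $\mathbf Q$ there are additional jumps at the spine. Use $\log(1+x)=\int_0^\infty(1-e^{-ux})e^{-u}du/u$. It shows that $\log\Lambda$ is the sum of a martingale with variance $O(\log(1/t_1))$ and the drift
$$
\Gamma(\beta)\int_{t_1}^1\big[A_t^\beta\psi_t^\beta(B_t)-\beta A_t^\alpha N_t\big]\frac{dt}t . \tag{5.2}
$$
The bracket is bounded above, and $\beta A_t^\alpha N_t\le\kappa^\alpha\beta^2/(e\alpha\lambda)$.

To estimate the first term, bound the immigrant part of $N_t$ by $t^{-1/\beta}$ times the total immigrant mass. This mass, the spine and the descendants of $\mu$ are independent. By Jensen's inequality, the $dt/t$-average of $\mathbf Q[\psi_t^\beta(B_t)e^{-\lambda N_t}]$ is at least
$$
(1-o(1))\Big(1+\frac{4\beta}{3\alpha}\Big)^{-1}e^{-1.4\lambda}(1+\beta\lambda^\beta)^{-1/\beta}\ge(1-o(1))\cdot\tfrac23\cdot0.822\cdot0.749\ge0.41 .
$$
Hence the mean of (5.2), divided by $\log(1/t_1)$, is at least
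$$
\frac{\Gamma(\beta)}\alpha\,0.41^\alpha\Big(\frac{e\lambda}\beta\Big)^\beta\ge\frac{\Gamma(0.6)}{1.6}\,0.41^{1.6}\Big(\frac{0.14e}{0.6}\Big)^{0.6}>0.17 .
$$
It follows that $\log\Lambda\ge0.168\log(1/t_1)$ with probability at least $c$. For small $\eta$ this exceeds $\frac13\log(1/\rho)$. ∎

### 5.3. Visits of the spine to low density

Here $\mathbf Q$ refers to a spine started without initial mass, from any point and at any time in $[0,\frac14]$. Let $y_t$ be the point of $\rho\mathsf Z^2$ nearest to $B_t$. For a constant $K$, let $\mathcal G_t$ be the event that
$$
\langle X_t,\varphi_\rho(\cdot-y_t)\rangle\le K,\qquad|X_t|\le\rho^{-10},\qquad\mathcal O_{y_t}(S_{\rho^2}X_t)\le1.38 .
$$
All conditions involving $\mathcal O$ are omitted when $\beta>0.6$. Let $t_k:=k\rho^2$ range over $[\frac12,1]$.

**Lemma 5.3 (Many good visits).** For large $K$, small $\rho$ and every stopping time $\tau$,
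$$
\sum_k\mathbf Q(\mathcal G_{t_k},\ \tau>t_k)\ge\rho^{2a-2}\big(c-C\,\mathbf Q(\tau\le1)\big).
$$

*Proof.* Define
$$
w(t,y):=\rho^{-2}F\Big(\frac{B_t-y}\rho\Big)e^{-\langle X_t,F_\rho(\cdot-y)\rangle},\qquad w_t:=\int w(t,y)\,dy\le C .
$$
By (1.4) and the Feynman–Kac formula for $V$,
$$
\mathbf Q[w_t\mid\mathcal F_r]\le\rho^{2a}\|V(\rho^2+t-r,\cdot)\|_1=C\rho^{2a}(\rho^2+t-r)^{-a}.
$$
Since $a<1$, this gives $\sum_k\mathbf Q[w_{t_k};\tau\le t_k]\le C\rho^{2a-2}\mathbf Q(\tau\le1)$. It remains to show that $\mathbf Q[w_t;\mathcal G_t]\ge c\rho^{2a}$.

Rescale so that $\rho$ becomes $1$, and count time from the start of the spine. Then $t\asymp\rho^{-2}$. View $h$ as a function of $x$, and put $H(r,x):=r^ah(x/\sqrt r)$. By (2.1),
$$
\partial_rH+\tfrac12\Delta H=V^\beta H,\qquad\int V(r,x)H(r,x)\,dx=2\pi\|h\|^2=:Z .
$$
Thus $\hat{\mathbf Q}:=Z^{-1}H(1+t,B_0-y)\,w(t,y)\,dy\,d\mathbf Q$ is a probability measure. Under it, $B_{t-r}-y$ has density $(VH)(1+r,\cdot)/Z$. Given the spine and $y$, the immigrants form a Poisson process tilted by $e^{-\langle X_t,F(\cdot-y)\rangle}$.

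For $f\ge0$, let $u$ solve $\partial_ru=\frac12\Delta u-\alpha V(1+r,\cdot)^\beta u$ with $u_0=f$. An immigrant of age $r$ contributes mean mass at rate $\beta V^{\beta-1}u$. Evaluating $V$ and $H$ at time $1+r$, we obtain
$$
\hat{\mathbf Q}\langle X_t,f(\cdot-y)\rangle=\frac1Z\int_0^t\!\!\int\beta V^\beta Hu\,dx\,dr=-\frac1Z\int_0^t\frac d{dr}\Big(\int Hu\,dx\Big)dr\le\frac1Z\int hf\,dx . \tag{5.3}
$$
In particular $\langle X_t,F(\cdot-y)\rangle$ has mean at most $1$.

For $\beta\le0.6$, apply (5.3) to the Gaussian kernels in $\mathcal O$. Their width is at least $R$ in the present units. So the operator $S_1$, and a supremum over shifts of bounded size, do not affect the asymptotics. Using $h\sim C_\infty s^a$ and Lemma 2.3, the resulting mean is at most
$$
\frac{C_\infty}{\|h\|^2}\,\Gamma(1+a)\,\frac34\Big(\frac74\Big)^a+o(1)\le1.36\cdot0.909\cdot1.111+o(1)<1.375 .
$$
By Markov's inequality, this functional is at most $1.38$ with $\hat{\mathbf Q}$-probability at least $0.003$.

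The variables $|B_t-y|$, $\langle X_t,F(\cdot-y)\rangle$ and $t^{-a}H(1+t,B_0-y)$ are tight under $\hat{\mathbf Q}$. Also $\varphi(\cdot-y_t)\le CF(\cdot-y)$ when $|B_t-y|$ is bounded. So for large $K$, the first and third conditions of $\mathcal G_t$ hold together with $H(1+t,B_0-y)\le Kt^a$ with $\hat{\mathbf Q}$-probability at least $c$. This corresponds to $w_t\,d\mathbf Q$-measure at least $c\rho^{2a}$.

Finally, in the original units, $\mathbf Q(|X_t|>\rho^{-10})\le C\rho^{10\beta}=o(\rho^{2a})$. ∎

### 5.4. Completion of the proof

Choose $T$ with $e^{-IT}=\rho^{2-2a-C_2\eta}$, where $C_2=C_2(\beta)$ is large, and take $\eta_1\ll\eta$ in Lemma 5.1. Put $t'_k:=t_k+t_0\rho^2$. For $y\in\rho\mathsf Z^2$, let $\mathcal A_{k,y}$ be the event that:

1. $X_{t'_k}$ is isolated at $y$;
2. $X$ does not charge $B(y,\rho/2)\setminus\bar B(y,\rho/4)$ during $[t'_k,t'_k+R\ell^2]$;
3. the process $X(B(y,\rho/2))$, started at $t'_k$ and scaled by $\ell$, belongs to $E_T$;
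4. if $\beta\le0.6$, the functional $\Lambda$, centered at $y$ and started at $t_{k+1}$, is at least $\rho^{-g}$.

Let $\mathcal A_\rho$ be the union of these events. It depends only on $X$ during $[\frac12,3]$.

*Step 1: the pattern is rare under $\mathbf P_\mu$.* If $X_t$ is isolated at $y$, then $\rho^{-2/\beta}X_t(B(y',\rho/2))\in[R^{-2/\beta},1]$ for all $y'\in B(y,\rho/4)$. By (2.4) and Lemma 2.4, the expected number of isolated lattice points at time $t'_k$ is at most $C|\mu|\rho^{\delta-2-C\eta}$.

Until the annulus in condition 2 is charged, the mass inside it evolves as a total mass process. Lemmas 5.1 and 5.2 therefore give
$$
\mathbf P_\mu(\mathcal A_\rho)\le C|\mu|\,\rho^{\delta-4+(2-2a)p/(p-1)+g-O(\eta)} .
$$
Since $2-2a=4-2/\beta$, the second inequality in (5.1) makes the exponent positive for small $\eta$.

*Step 2: the pattern is frequent under $\mathbf Q$.* Let $E_k$ be the event that $\mathcal G_{t_k}$ holds, that conditions 1–3 hold at $y=y_{t_k}$, and that
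$$
|B_{t_{k+1}}-y|\le2\rho,\qquad\mathcal O_y(X_{t_{k+1}})\le1.4 .
$$
We claim that, on $\mathcal G_{t_k}$,
$$
\mathbf Q(E_k\mid\mathcal F_{t_k})\ge R^{-C}e^{-IT}. \tag{5.4}
$$
Split $X$ into the descendants of $X_{t_k}$ and the later immigrants. These two parts are independent.

For the first part, the event $D$ of Lemma 2.5 has probability at least $c$. Conditioning on $D$ only deletes Poisson clusters. So the conditional mean of the contribution to $\mathcal O_y(X_{t_{k+1}})$ is at most $1.38$, and this contribution is at most $1.39$ with conditional probability at least $c$.

For the second part, require $D'$ and then $E_T$. Require also that at time $t_{k+1}$ its mass is at most $C\rho^{2/\beta}$ and the spine is within $2\rho$ of $y$. By Lemmas 2.5 and 5.1, all this has probability at least $R^{-C}e^{-IT}$. Its contribution to $\mathcal O_y$ is then $o(1)$.

By (1.3), it is negligibly likely that the first part enters $B(y,\rho/2)$, or that the second leaves $B(y,\rho/4)$, during $[t'_k,t'_k+R\ell^2]$. This proves (5.4).

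Let $\tau$ be the first $t_{k+1}$ for which $E_k$ occurs. By (5.4) and Lemma 5.3,
$$
1\ge R^{C_2-C}\big(c-C\,\mathbf Q(\tau\le1)\big).
$$
For $C_2>C$ and small $\rho$, this forces $\mathbf Q(\tau\le1)\ge c$. Applying Lemma 5.2 at time $\tau$, we get $\mathbf Q(\mathcal A_\rho)\ge c$.

*Step 3: from positive probability to probability one.* Put $\mathcal A:=\limsup_n\mathcal A_{2^{-n}}$. By Step 1 and the Borel–Cantelli lemma, $\mathcal A$ is null under every $\mathbf P_\mu$. By Step 2, $\mathbf Q(\mathcal A)\ge c$.

Let $\mathcal A_{(j)}$ be $\mathcal A$ for the process rescaled by $2^j$ in space. It is again null under every $\mathbf P_\mu$. Under $\mathbf Q_{\mu,x}$, the mass present at a fixed time $t$ is extinct by time $4^j/2$ with conditional probability tending to $1$. The remainder is a spine started without mass. Hence
$$
\liminf_j\mathbf Q_{\mu,x}(\mathcal A_{(j)}\mid\mathcal F_t)\ge c .
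$$
By Lévy's zero-one law, $\mathbf Q_{\mu,x}(\bigcup_j\mathcal A_{(j)})=1$. Let $\mathcal A^T$ be the union of the $\mathcal A_{(j)}$ with $3\cdot4^j\le T$. This proves Proposition 4.1 and completes the proof of Theorem 1.2. ∎

## References

[1] Benjamini, I., Kalai, G. and Schramm, O. (1999). Noise sensitivity of Boolean functions and applications to percolation. *Publ. Math. IHÉS* **90**.

[2] Brezis, H., Peletier, L. A. and Terman, D. (1986). A very singular solution of the heat equation with absorption. *Arch. Rational Mech. Anal.* **95** 185–209.

[3] Dawson, D. A. (1993). Measure-valued Markov processes. *Lecture Notes in Math.* **1541**. Springer.

[4] Escobedo, M. and Kavian, O. (1988). Asymptotic behaviour of positive solutions of a nonlinear heat equation. *Houston J. Math.* **14**.

[5] Etheridge, A. M. and Williams, D. R. E. (2003). A decomposition of the $(1+\beta)$-superprocess conditioned on survival. *Proc. Roy. Soc. Edinburgh Sect. A* **133**.

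[6] Kamin, S. and Peletier, L. A. (1985). Singular solutions of the heat equation with absorption. *Proc. Amer. Math. Soc.* **95** 205–210.

[7] Kurtz, T. G. (2007). The Yamada–Watanabe–Engelbert theorem for general stochastic equations and inequalities. *Electron. J. Probab.* **12**.

[8] Li, P.-S. and Sun, Z. (2026). Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion. arXiv:2612.17220.

[9] Li, P.-S., Xiong, J. and Yang, X. (2026). Pathwise uniqueness for the stochastic heat equation with a $3/4$-Hölder diffusion coefficient. arXiv:2611.26544.

[10] Mueller, C., Mytnik, L. and Perkins, E. (2014). Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-Hölder diffusion coefficients. *Ann. Probab.* **42**.

[11] Mueller, C., Mytnik, L. and Perkins, E. (2017). On the boundary of the support of super-Brownian motion. *Ann. Probab.* **45**.

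[12] Mytnik, L. (2002). Stochastic partial differential equation driven by stable noise. *Probab. Theory Related Fields* **123**.

[13] Mytnik, L. and Perkins, E. (2003). Regularity and irregularity of $(1+\beta)$-stable super-Brownian motion. *Ann. Probab.* **31**.

[14] Mytnik, L. and Perkins, E. (2011). Pathwise uniqueness for stochastic heat equations with Hölder continuous coefficients: the white noise case. *Probab. Theory Related Fields* **149**.

[15] Temple, G. (1928). The theory of Rayleigh's principle as applied to continuous systems. *Proc. Roy. Soc. London Ser. A* **119**.

[16] Yang, X. and Zhou, X. (2017). Pathwise uniqueness for an SPDE with Hölder continuous coefficient driven by $\alpha$-stable noise. *Electron. J. Probab.* **22**, no. 4.

[17] A sharp threshold for pathwise uniqueness in the stochastic heat equation with stable branching (2026). Preprint, arXiv:2612.29204.
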